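\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\NS}{\mathbb{S}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Leg}{\mathfrak{Leg}}
\newcommand{\HLeg}{\widehat{\mathfrak{Leg}}}
\newcommand{\FLeg}{\mathfrak{FLeg}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\std}{\operatorname{std}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\tb}{\operatorname{tb}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\U}{\operatorname{U}}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\begin{document}

\title{Exchange moves generate the loops of Legendrian links}
\author{Claude}
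\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 53D10. Secondary: 57K33.}

\begin{abstract}
This article gives generators for the fundamental group of every path component of the space of Legendrian links in the standard contact $3$-sphere. Each Legendrian link has a grid diagram, which an algorithm can find, such that every loop based at the link is homotopic to a loop of grid diagrams of that fixed size. In particular, all these groups are finitely generated.

As the main application we determine the smoothly trivial loops of two classes of hyperbolic links: those with a rigid grid diagram, and closures of pseudo-Anosov positive braids containing a full twist. For these links every formally contractible loop is contractible.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Context and motivation}

T. K\'alm\'an \cite{Kal} showed that a loop of Legendrian knots can be smoothly trivial and yet act non-trivially on Legendrian contact homology (LCH). Many further loops have been found since then. Some produce infinitely many Lagrangian fillings \cite{CG,CN}. Others come from the parametric satellites and connected sums of E. Fern\'andez, J. Mart\'inez-Aguinaga and F. Presas \cite{FMPsat}. Monodromy and the formal invariants of \cite{FMPformal} can show that such loops are non-trivial, but they cannot show that a list of loops is complete.

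Complete lists are known for special links, for which the whole homotopy type of the embedding space has been computed. These include the unknots with $\tb+|\rot|=-1$ \cite{FMPtight} and, by work of E. Fern\'andez and H. Min \cite{FM}, the positive Seifert fibered links and sufficiently positive iterated torus knots with maximal $\tb$. Those computations rest on the Seifert pieces of the exterior. We are not aware of an earlier computation for a hyperbolic knot, or of a result that gives generators for an arbitrary link.

This article gives a finite and complete list of generators for every Legendrian link.

\subsection{Loops of grid diagrams}

Links are non-empty and oriented, their components are numbered, and maps between links respect these data. Contactomorphisms preserve the coorientation. We write $\HLeg$ for the space of Legendrian links in $(\NS^3,\xi_{\std})$ and $\Leg$ for the space of their parametrizations. For $L\in\HLeg$, let $\M(L)$ be the group of path components of the group of contactomorphisms of $(\NS^3,L)$. Let $\Sym(L)$ be the analogous group for orientation-preserving diffeomorphisms. By isotopy extension, a loop based at $L$ has a mapping class in $\M(L)$, and hence one in $\Sym(L)$.

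A grid diagram $R$ defines two Legendrian links of the same smooth type: $L_+(R)$ for $\xi_+=\xi_{\std}$, and $L_-(R)$ for the mirror structure $\xi_-$. Let $\Sym_\pm(R)\subseteq\Sym(R)$ be the subgroups of their common smooth mapping class group that are realized by $\xi_\pm$-contactomorphisms. A \textbf{loop of grid diagrams} slides the edges of a diagram, performs finitely many exchange moves, and returns to the initial diagram. It never changes the number of edges. Precise definitions are in Section \ref{sec:grids}.

\begin{theorem}\label{thm:main}
Let $R$ be a grid diagram. A loop in $\HLeg$ based at $L_+(R)$ is homotopic to a loop of grid diagrams based at $R$ if and only if its smooth mapping class lies in $\Sym_-(R)$. In particular, this is the case for every loop that is contractible through smooth links.
\end{theorem}

Enlarging the diagram once removes the condition for all loops at the same time.

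\begin{theorem}\label{thm:fg}
Every Legendrian link $L$ has a grid diagram $R$ such that every loop based at $L_+(R)$ is homotopic to a loop of grid diagrams based at $R$. An algorithm finds $R$, and a finite generating set of $\pi_1(\HLeg,L)$, from any diagram of $L$. Moreover, the following groups are finitely generated:
\begin{itemize}
\item[(i)] the fundamental group of every path component of the space of Legendrian links, parametrized or not, in $(\NS^3,\xi_{\std})$ or in $(\R^3,\xi_{\std})$;
\item[(ii)] the contact mapping class group of the exterior of every such link in $\NS^3$, relative to the boundary;
\item[(iii)] the image of K\'alm\'an's LCH monodromy, for every Legendrian knot in $\R^3$.
\end{itemize}
\end{theorem}

There is no hypothesis on the link. It may be split, composite, a satellite or stabilized.

The closest earlier work is that of I. Dynnikov and M. Prasolov \cite{DP}, which builds on \cite{DS}. They classify grid diagrams up to exchange moves in terms of $L_\pm(R)$ and the \emph{smooth} groups $\Sym_\pm(R)$, and they deduce that Legendrian isotopy is decidable. Their theorem is an essential input here. It does not see the kernel of $\M(L)\to\Sym(L)$, which contains K\'alm\'an's loops and the class of every formally trivial loop. Theorem \ref{thm:main} controls this kernel.

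\subsection{Loops of hyperbolic links}

A grid diagram is \textbf{rigid} if it admits no exchange move. A braid $\beta\in B_n$ is \textbf{twist positive} if it is the product of the full twist $\Delta^2$ and a positive braid. Let $\Lambda_\beta$ be the usual Legendrian (rainbow) closure of a positive braid $\beta$. Its \textbf{K\'alm\'an loop} carries each crossing of $\beta$ once around the closure. Let $\FLeg$ be the space of formal Legendrian embeddings \cite{FMPformal}.

\begin{theorem}\label{thm:hyp}
Let $L$ be a Legendrian link with hyperbolic complement.
\begin{itemize}
\item[(i)] If $L$ has a rigid grid diagram, then $\M(L)\to\Sym(L)$ is injective.
\item[(ii)] If $L=\Lambda_\beta$ with $\beta$ twist positive and pseudo-Anosov, then the kernel of $\M(L)\to\Sym(L)$ is infinite cyclic, generated by the K\'alm\'an loop.
\end{itemize}
In both cases $\pi_1(\Leg)\to\pi_1(\FLeg)$ is injective on the component of $L$.
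\end{theorem}

Fern\'andez and Min \cite{FM} asked whether a formally contractible sphere of Legendrians can be non-contractible. Theorem \ref{thm:hyp} shows that for these links a loop cannot. Examples are plentiful. By Thurston's hyperbolic Dehn filling theorem, part (ii) applies to $\beta_0\Delta^{2k}$ for every pseudo-Anosov braid $\beta_0$ and all large $k$. Part (i) applies to the simplest hyperbolic knot, and there we obtain the whole group.

\begin{corollary}\label{cor:eight}
Let $L$ be the Legendrian figure-eight knot with maximal $\tb$. The action of $\U(2)$ on $\NS^3$ induces an isomorphism $\Z\cong\pi_1(\U(2))\to\pi_1(\HLeg,L)$.
\end{corollary}

\subsection{Rigidifying links}

The proof of Theorem \ref{thm:main} turns a question about loops of $L$ into a question about isotopy classes of larger links. It does so through the following contact analogue of the Alexander method for surfaces.

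\begin{theorem}\label{thm:rigid}
Every Legendrian link $L$ is a sublink of a hyperbolic Legendrian link $\Lambda$ such that $\Sym(\Lambda)$ is trivial and the forgetful map $\M(\Lambda)\to\M(L)$ is trivial.
\end{theorem}

Thus a contact mapping class of $L$ is determined by where it sends $\Lambda\setminus L$. The corresponding statement for a Legendrian \emph{graph} follows from \cite{FMPtight}; see also \cite{GM}. The work in Section \ref{sec:rigid} consists in replacing the graph by a link, so that \cite{DP} applies.

Our method gives generators. It gives neither relations nor information on higher homotopy groups.

\section{Grid diagrams and Legendrian links}\label{sec:grids}

In this Section we set up the space of grid diagrams, state the results of Dynnikov and Prasolov that we need, and prove two lemmas about adding components to a diagram.

\subsection{Contact mapping classes}\label{sub:mcg}

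Write the points of $\NS^3\subset\mathbb{C}^2$ as $(\cos\tau\,e^{i\varphi},\sin\tau\,e^{i\theta})$ with $0\le\tau\le\pi/2$, and set
\[\xi_\pm=\ker(\sin^2\tau\,d\theta\pm\cos^2\tau\,d\varphi).\]
The \textbf{axes} are the circles $A=\{\tau=0\}$ and $B=\{\tau=\pi/2\}$. Away from them, a $\xi_+$-Legendrian curve is determined by its \textbf{toric front}. This is its projection to the torus $\T^2$ with coordinates $(\theta,\varphi)$, and it has slope $d\varphi/d\theta=-\tan^2\tau$.

The contactomorphism group of $\xi_+$ is homotopy equivalent to $\U(2)$ \cite{EM,Hat}. Contact isotopy extension therefore gives an exact sequence
\begin{equation}\label{eq:exact}
\pi_1(\U(2))\to\pi_1(\HLeg,L)\to\M(L)\to1.
\end{equation}
We call the loops coming from $\U(2)$ \textbf{unitary}. They are generated by a full rotation of the coordinate $\theta$.

The space of contact tubular neighborhoods of a Legendrian embedding is contractible \cite[\S2.1]{FMPsat}, and the same proof works for arcs relative to their ends. Hence every class in $\M(L)$ has a representative that is the identity on a given standard neighborhood of $L$. The loop that reparametrizes one component induces the trivial class in $\M(L)$. On the exterior of $L$ it induces a Dehn twist along a boundary torus, in the direction of the contact framing. We call this contactomorphism a \textbf{reparametrization twist}.

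\subsection{The space of grid diagrams}\label{sub:space}

A \textbf{grid diagram} is a finite set $R\subset\T^2$ of signed vertices that meets each circle $\{\theta=\text{const}\}$ or $\{\varphi=\text{const}\}$ either not at all or in two vertices of opposite signs. Such a pair is a vertical or a horizontal \textbf{edge}, respectively. The arcs $\{v\}\times[0,\pi/2]$ with $v\in R$, oriented by the signs, form a piecewise smooth link $\widehat R$ that is tangent to both $\xi_+$ and $\xi_-$. It has a corner on $A$ for each horizontal edge and a corner on $B$ for each vertical edge. We number its components.

Let $\G$ be the space of diagrams in which we also allow one pair of parallel edges to lie on the same circle, provided that their four endpoints are distinct and the two pairs do not alternate. These degenerate diagrams form \textbf{walls}, which cut $\G$ into \textbf{chambers}. The chambers are the combinatorial types of diagrams, and crossing a wall is an \textbf{exchange move}. The exchange moves of \cite{DP} slide one edge across several walls, so they generate the same equivalence relation. A loop of grid diagrams is a loop in $\G$.

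For a fixed number of vertices there are finitely many chambers and walls. Each chamber deformation retracts onto the $2$-torus of translates of an evenly spaced diagram. Hence $\pi_1(\G,R)$ has a finite generating set that can be listed: two generators for each chamber in the component of $R$, and at most one for each wall.

We now pass to smooth Legendrian links. Near $A$ use the coordinates $(w,\varphi)$, where $w=\tan\tau\,e^{i\theta}$. Then $\xi_\pm=\ker(|w|^2d\theta\pm d\varphi)$, and a corner consists of two rays in a plane $\{\varphi=\text{const}\}$. Replace their part in $\{|w|\le\varepsilon\}$ by an embedded smooth arc in that disc, rescaled from an arc in the unit disc. If two corners lie at nearly the same level, choose disjoint arcs; this is possible because their endpoints do not alternate. Lift each arc to a $\xi_\pm$-Legendrian arc. Its ends are displaced by $O(\varepsilon^2)$, and we close up by a Legendrian perturbation of that size of the rest of $\widehat R$. Proceed in the same way near $B$. We call the result $L_\pm(R)$, or any sufficiently small Legendrian perturbation of it, a \textbf{rounding} of $R$.

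Systems of disjoint arcs in a disc with prescribed ends form a contractible space. So roundings exist over any compact family in $\G$ once $\varepsilon$ is small, and they are unique up to homotopy. In particular there is a homomorphism
\[\pi_1(\G,R)\to\pi_1(\HLeg,L_+(R)),\]
and likewise for $\xi_-$. Deleting components takes roundings to roundings. The links $L_+(R)$ and $L_-(R)$ are related by a canonical small smooth isotopy, which we use to identify their exteriors and their groups $\Sym(R)$.

\subsection{The theorem of Dynnikov and Prasolov}

A stabilization of a diagram replaces a vertex by three nearby vertices \cite{DP,NT}. A stabilization of \textbf{type I} changes $L_+(R)$ by a Legendrian isotopy in the complement of the other components. It changes $L_-(R)$ by a Legendrian stabilization, whose sign and component can be prescribed. For \textbf{type II} the roles are reversed.

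\begin{theorem}[Dynnikov--Prasolov \cite{DP}]\label{thm:DP}\leavevmode
\begin{itemize}
\item[(a)] Suppose that $\Sym(R)$ is trivial and that $L_\pm(R')$ is Legendrian isotopic to $L_\pm(R)$ for both signs. Then $R$ and $R'$ lie in the same path component of $\G$.
\item[(b)] There is an algorithm that, given $R$, finds a diagram $R'$ obtained from $R$ by type I stabilizations such that $\Sym_-(R')=\Sym(R')$.
\end{itemize}
\end{theorem}

Part (a) is a special case of the fact that exchange classes with the Legendrian types of $R$ correspond to the double cosets $\Sym_-(R)\backslash\Sym(R)/\Sym_+(R)$; see \cite[Theorem 1.2 and \S4]{DP}, and \cite{PS} for this formulation. For knots it is due to Dynnikov and Shastin \cite{DS}.

For (b), an algorithm finds chains of moves that generate $\Sym(R)$ \cite[\S3]{DP}. After as many type I stabilizations as these chains contain, every symmetry is induced by a closed chain with no type I stabilizations \cite[Proposition 4.1]{DP}. Such a chain has no type I destabilizations either, since they raise $\tb(L_-)$. It is therefore a $\xi_-$-Legendrian isotopy.

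\subsection{Adding components}

\begin{lemma}\label{lem:approx}
Let $K$ be a $\xi_+$-Legendrian link disjoint from $L_+(R)$. There is a diagram $R\sqcup Q$ such that $L_+(Q)$ is Legendrian isotopic to $K$ in the complement of $L_+(R)$.
\end{lemma}

\begin{proof}
Choose the rounding of $R$ so that, in a Darboux box around each corner, it is the $1$-jet of a function. A cut-off fiberwise dilation centered on this $1$-jet preserves $L_+(R)$ and pushes $K$ out of a smaller box containing the rounded part. We may then shrink the rounding as much as we like without crossing $K$.

After a small perturbation, $K$ misses the axes and its toric front is generic and misses the vertices of $R$. Approximate this front by a rectilinear curve with short edges, as in the usual proof that every Legendrian link has a diagram \cite{NT}. Choose the edges on circles not used by $R$. This gives $Q$, together with an isotopy of fronts from $K$ to $L_+(Q)$ inside a thin neighborhood of the front of $K$. The lifted isotopy misses the axes and the arcs over the vertices of $R$. It therefore misses $L_+(R)$ once the rounding of $R$ is small enough.
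\end{proof}

\begin{lemma}\label{lem:FT}
Smoothly isotopic Legendrian links in a contact $3$-manifold have Legendrian isotopic stabilizations.
\end{lemma}

\begin{proof}
For knots this is the Fuchs--Tabachnikov theorem \cite{FT}, proved in arbitrary contact $3$-manifolds in \cite[Theorem 1]{DG}. For links, cut the isotopy into steps so short that during each of them the components stay in pairwise disjoint open solid tori. Replace the intermediate links by close Legendrian approximations, and apply the case of knots in each solid torus.
\end{proof}

\section{Rigidifying links}\label{sec:rigid}

In this Section we prove Theorem \ref{thm:rigid}. We first enlarge $L$ to a Legendrian graph. We then record each new edge by a small unknot bounding a twice-punctured disc. Further components prevent the edge from changing when the disc is moved.

\subsection{A graph and its cycles}

A \textbf{tie} of a Legendrian link is a Legendrian arc $e$ that meets the link only at its two endpoints, its \textbf{feet}, and that has the following local model in $(\R^3,\ker(dz-y\,dx))$. The arc is $\{|x|\le1,\ y=z=0\}$, and the link consists of the two lines $\{x=\pm1,\ z=0\}$. Any Legendrian arc that is not tangent to the link at its ends can be put in this form by a small isotopy. Different ties are always disjoint.

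\begin{lemma}\label{lem:spine}
There is a graph $G_0$, consisting of $L$ and finitely many ties, such that every contactomorphism that is the identity near $G_0$ is trivial in $\M(L)$.
\end{lemma}

\begin{proof}
Take a contact cell decomposition whose $1$-skeleton contains $L$ \cite{GiICM}. Then $L$ lies on a page $\Sigma$ of a supporting open book, and each component of $\Sigma\setminus L$ meets $\partial\Sigma$. So $L$ can be completed to a spine $G_0$ of $\Sigma$ by disjoint arcs with ends on $L$. By Legendrian realization on the convex surface formed by two pages, we may take these arcs to be ties.

The exterior of a standard neighborhood of $G_0$ is a tight handlebody. The product discs over a basis of arcs of $\Sigma$ meet its dividing set twice each, so it is a standard contact handlebody in the sense of \cite{FMPtight}. The group of contactomorphisms of such a handlebody that are the identity near the boundary is weakly contractible \cite[\S1.4]{FMPtight}.
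\end{proof}

Add a Legendrian unknot $O$ disjoint from $G_0$ and put $L_0=L\cup O$. Add ties from $O$ to $L$, so that each interval between consecutive old feet receives at least one and each component of $L$ receives at least two. Call the resulting graph $G$. Removing any tie together with its feet leaves $G$ connected. Consequently:

\begin{itemize}
\item[$(*)$] Let $e$ be a tie with feet $p$ and $q$. For each choice of one of the two directions of $L_0$ at $p$, and one of the two at $q$, some embedded cycle of $G$ contains $e$ and leaves it in these directions.
\end{itemize}

For each embedded cycle $c\subset G$, push $c$ off by the Reeb flow for a short time and smooth its corners. Using different times for different cycles, we obtain Legendrian knots $w_c$ that are disjoint from $G$ and from each other. They satisfy $\tb(w_c)=\lk(c,w_c)=\tb(c)$.

\begin{lemma}\label{lem:witness}
If a piecewise smooth Legendrian knot $c'$ is topologically isotopic to $c$ in $\NS^3\setminus w_c$, then $\tb(c')\le\tb(c)$.
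\end{lemma}

\begin{proof}
Smooth the corners of $c'$. The link $c'\cup-w_c$ bounds an embedded annulus, so Bennequin's inequality \cite{Ben} gives
\[0\ge\tb(c'\cup-w_c)=\tb(c')+\tb(w_c)-2\lk(c',w_c)=\tb(c')-\tb(c).\qedhere\]
\end{proof}

\subsection{Twice-punctured discs}

We use the standard results of convex surface theory \cite{GiConv,Hon1}. The positive and negative regions of a convex surface are denoted by $R_\pm$.

\begin{lemma}\label{lem:disc}
Every neighborhood of a tie $e$ contains a convex disc $D_e\supset e$, with Legendrian boundary and $\tb(\partial D_e)=-1$, that meets $L_0$ transversely and only at the feet of $e$. The transverse contact vector field can be chosen tangent to $L_0$ near the feet, and so that the interior of $e$ lies in $R_+$.
\end{lemma}

\begin{proof}
In the local model consider the plane $S=\{z=xy/2\}$. It contains $e$, and the contact form restricts to $\lambda=\frac12(x\,dy-y\,dx)$ on it. The contact Hamiltonian
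\[H=(1-x^2)(1-y^2)-2xyz\]
vanishes on the two lines $\{x=\pm1,\ z=0\}$, so its vector field is tangent to them. Its restriction to $S$ is $u=1-x^2-y^2$, and $u\,d\lambda+\lambda\wedge du=dx\wedge dy$. Hence the vector field is transverse to $S$, and the dividing set is the unit circle.

Fix a small $\delta>0$. Take a disc in $S\cap\{|x|<1+\delta\}$ whose interior contains $e$ and the upper half of the circle, and whose boundary crosses the circle twice. Make its boundary Legendrian by a small perturbation that is fixed near $e$. Finally apply the contactomorphism $(x,y,z)\mapsto(x,sy,sz)$ with $s>0$ small. It preserves the model graph and takes the disc into the given neighborhood.
\end{proof}

Choose the discs $D_e$ disjoint from each other and from all the knots $w_c$. Put
\[\Lambda_1=L_0\cup\bigcup_e\partial D_e\cup\bigcup_c w_c,\]
and let $X$ be the exterior of a thin standard neighborhood of $\Lambda_1$. After a small perturbation fixing the ties, $P_e=D_e\cap X$ is a convex pair of pants with Legendrian boundary. Its boundary consists of meridians $m_p$ and $m_q$ at the two feet of $e$, and of a longitude of $\partial D_e$. Each of the three curves meets the dividing set of $\partial X$ twice. Write $P=\bigcup_eP_e$.

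Let $P'=\bigcup_eP'_e$ be any convex surface obtained from $P$ by a smooth isotopy in $X$ that is fixed near $\partial X$. Together with $D_e\setminus X$, the surface $P'_e$ forms a convex disc in $\NS^3$ whose boundary has $\tb=-1$. By tightness, the dividing set of this disc is a single arc. So the dividing set of $P'_e$ consists of three arcs, one between each pair of boundary circles, and $R_\pm(P'_e)$ are discs.

There is thus a unique isotopy class of arcs in $R_+(P'_e)$ that agree with $e$ near $\partial X$. Realize such an arc as a Legendrian arc and complete it by $e\setminus X$. We call the resulting arcs the \textbf{ties of $P'$}. By Giroux's flexibility theorem with parameters, they are well defined up to Legendrian isotopy supported in the interior of $X$, and they are unchanged by isotopies of $P'$ through convex surfaces. The ties of $P$ are the original ones.

\begin{proposition}\label{prop:ties}
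The ties of $P'$ are Legendrian isotopic to the ties of $P$ by an isotopy supported in the interior of $X$.
\end{proposition}

\begin{proof}
By isotopy discretization \cite{Col,Hon2}, one can pass from $P$ to $P'$ by finitely many isotopies through convex surfaces and bypass attachments, all fixed near $\partial X$. We argue by induction. Assume that the claim holds for $P'$, and let $P''$ be obtained from $P'$ by a bypass attached on either side along an arc $a\subset P'_e$. The dividing set cuts $a$ into two halves $a_\pm\subset R_\pm$. Let $e'$ and $e''$ be the ties on $P'_e$ and $P''_e$. The other ties are not affected. There are three cases.

\emph{Case 1: one half of $a$ has both ends on the same dividing arc.} Since $R_\pm$ are discs, this half cuts off a bigon. If the remaining endpoint of $a$ lies on the bigon, then the other half cuts off a smaller bigon, and we use that one instead. The bypass now either creates a closed dividing curve, which is impossible, or is trivial. A trivial bypass is realized by an isotopy through convex surfaces \cite{Hon2}, so the ties are unchanged.

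\emph{Case 2: $a_+$ joins the two dividing arcs that end on the longitude of $\partial D_e$.} Then $e'$ can be chosen disjoint from $a$. The bypass changes the surface only near $a$, so we may take $e''=e'$.

\emph{Case 3: all other arcs.} We show that this case does not occur. Here $a_+$ separates $m_p$ from $m_q$ in the disc $R_+$, and $a_-$ joins two different dividing arcs. Identify $P''_e$ with $P'_e$ through the layer between them. The new positive region is obtained from the old one by cutting along $a_+$ and attaching a band parallel to $a_-$. So $e''$ runs once through this band.

Collapse $P'_e$ onto the graph dual to its dividing set, which has two vertices and three edges. Then $e''$ becomes a reduced loop of length two, while $e'$ becomes constant. Hence $e''$ is not isotopic to $e'$ relative to the ends. Two arcs from $m_p$ to $m_q$ in a pair of pants, with the same ends, differ only by twisting at the ends. So $e''$ is obtained from $e'$ by $i$ Dehn twists along $m_p$ and $j$ along $m_q$, with $(i,j)\neq(0,0)$.

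Let $G'$ and $G''$ be the graphs formed by $L_0$ and the ties of $P'$ and of $P''$. We isotope $G''$ to $G'$ in the complement of all the $w_c$. First slide $P''_e$ back to $P'_e$. Then undo the Dehn twists by rotating a short tube around $L_0$, making $i$ full turns at $p$ and $j$ full turns at $q$.

Let us follow the contact framing. Along the part of either tie in $X$ it is given by the positive normal to the surface, because the tie lies in $R_+$. The isotopy therefore matches the contact framings of $e''$ and $e'$. On $L_0$, the rotation at $p$ adds $i$ twists to the framing on one side of $p$ and $-i$ twists on the other side. The same happens at $q$ with $j$. By $(*)$ we can choose a cycle $c$ through $e$ that leaves each foot on whichever side we wish. For the appropriate choice, the corresponding cycles $c'\subset G'$ and $c''\subset G''$ satisfy
\[\tb(c'')=\tb(c')+|i|+|j|>\tb(c').\]
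By the inductive hypothesis, $c'$ is Legendrian isotopic to $c$ in the complement of $w_c$. So $c''$ is topologically isotopic to $c$ in that complement and has larger $\tb$. This contradicts Lemma \ref{lem:witness}.
\end{proof}

\subsection{Removing the smooth symmetries}

\begin{lemma}\label{lem:asym}
Every link in $\NS^3$ is a sublink of a hyperbolic link $\Lambda$ with $\Sym(\Lambda)$ trivial.
\end{lemma}

\begin{proof}
Add two split positive Hopf links $H_1\cup H_2$ and $H_3\cup H_4$. Then add a knot that makes the complement hyperbolic \cite{My}. By Mostow rigidity, $\Sym(\Lambda)$ is realized by a finite group of diffeomorphisms of $\NS^3$. Suppose that it contains an element $f$ of prime order $r$. Recall that $f$ preserves each oriented component. Bars will denote images in the quotient by $f$.

If $f$ acts freely, then $\bar H_1$ and $\bar H_3$ both generate the first homology $\Z/r$ of the quotient. The linking form is non-degenerate, so $\lk(H_1,H_3)\not\equiv0 \pmod r$. This is false.

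Otherwise the fixed set of $f$ is a circle, and a component that meets it coincides with it. So one of the Hopf links, say $H_1\cup H_2$, misses the fixed set. The quotient is a homology sphere, and $1=\lk(H_1,H_2)=r\lk(\bar H_1,\bar H_2)$. This is also false.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Apply Lemma \ref{lem:asym} to $\Lambda_1$ and make the new components Legendrian. Let $\phi$ be a contactomorphism preserving the resulting link $\Lambda$. Then $\phi$ is trivial in $\Sym(\Lambda_1)$, and we now forget the new components.

Without changing its class in $\M(\Lambda_1)$, we may assume that $\phi$ is the identity outside $X$ and near $\partial X$. Its class in $\pi_0\Diff(X,\partial X)$ is a product of Dehn twists along the boundary tori. On each torus that meets $P$, the contact longitude and the slope of $\partial P$ form a basis of homology. After composing $\phi$ with reparametrization twists, we may therefore assume that on these tori only twists parallel to $\partial P$ occur. Such twists can be chosen to preserve $P$ as a set. Hence the convex surface $\phi(P)$ is smoothly isotopic to $P$ by an isotopy fixed near $\partial X$.

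The ties of $\phi(P)$ are the images of the original ties. By Proposition \ref{prop:ties} and isotopy extension, $\phi$ is contact isotopic, relative to a neighborhood of $\Lambda_1$, to a map that fixes every tie pointwise. By Subsection \ref{sub:mcg} we can deform it further to be the identity near $G$. Lemma \ref{lem:spine} now shows that $\phi$ is trivial in $\M(L)$.
\end{proof}

\section{Generators of the fundamental group}

In this Section we combine Theorems \ref{thm:rigid} and \ref{thm:DP}. The idea is to draw the auxiliary components and their image under a given contactomorphism next to the same diagram $R$. Exchange moves turn one picture into the other, and in doing so they move $R$ along the required loop.

\begin{proof}[Proof of Theorem \ref{thm:main}]
A loop in $\G$ gives loops of $L_+(R)$ and of $L_-(R)$ with the same smooth mapping class. So the condition is necessary.

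For the converse put $L=L_+(R)$, and let $g$ represent the class in $\M(L)$ of the given loop. By hypothesis there is a $\xi_-$-contactomorphism $h$ that preserves $L_-(R)$ and has the same class as $g$ in $\Sym(R)$. Let $\Lambda=L\sqcup K$ be given by Theorem \ref{thm:rigid}. Lemma \ref{lem:approx} provides diagrams $R\sqcup Q$ and $R\sqcup Q'$ such that
\begin{equation}\label{eq:plus}
L_+(Q)\simeq K\quad\text{and}\quad L_+(Q')\simeq g(K)
\end{equation}
by Legendrian isotopies in the complement of $L$.

Since $g$ and $h$ are isotopic as maps of pairs, $h(L_-(Q))$ and $L_-(Q')$ are smoothly isotopic in the complement of $L_-(R)$. Apply Lemma \ref{lem:FT} in this complement, and realize the stabilizations by type I stabilizations of $Q$ and $Q'$. This preserves \eqref{eq:plus} and does not change $R$. We may therefore assume that
\[L_-(Q')\simeq h(L_-(Q))\]
by a Legendrian isotopy in the complement of $L_-(R)$.

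The contactomorphism groups of $\xi_\pm$ are connected. So $L_\pm(R\sqcup Q)$ and $L_\pm(R\sqcup Q')$ are Legendrian isotopic for both signs. Moreover, $\Sym(R\sqcup Q)\cong\Sym(\Lambda)$ is trivial. By Theorem \ref{thm:DP}(a) there is a path in $\G$ from $R\sqcup Q$ to $R\sqcup Q'$. Deleting the auxiliary components turns it into a loop $\ell$ based at $R$.

Extend the $\xi_+$-rounding of the whole path to a contact isotopy, and let $f$ be its final map. Then $f$ represents the class of $\ell$ in $\M(L)$, and $f(L_+(Q))=L_+(Q')$. By \eqref{eq:plus} we can change $f$, by contact isotopies supported away from $L$, so that $f(K)=g(K)$. Now $g^{-1}f$ preserves $\Lambda$, so it is trivial in $\M(L)$ by Theorem \ref{thm:rigid}.

Thus $\ell$ and the given loop have the same class in $\M(L)$. By \eqref{eq:exact} they differ by a multiple of the full rotation of $\theta$, which is also a loop of grid diagrams.
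\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fg}]
Start from any diagram of $L$ and apply Theorem \ref{thm:DP}(b). The resulting diagram $R$ still represents $L$ and satisfies $\Sym_-(R)=\Sym(R)$. By Theorem \ref{thm:main}, the map $\pi_1(\G,R)\to\pi_1(\HLeg,L)$ is onto. A finite generating set of $\pi_1(\G,R)$ can be listed as in Subsection \ref{sub:space}.

The fiber of $\Leg\to\HLeg$ is homotopy equivalent to a torus, so $\pi_1(\Leg)$ is also finitely generated. The contact mapping class group of the exterior is a quotient of $\pi_1(\Leg)$, which gives (ii).

For $\R^3$, consider the space of pairs $(L',x)$ with $x\in\NS^3\setminus L'$. It fibers over $\HLeg$ with fiber the link complement, so the fundamental groups of its components are finitely generated. Since $\operatorname{SU}(2)$ acts simply transitively on $\NS^3$, this space is the product of $\NS^3$ with the space of Legendrian links in the complement of a point, that is, in $(\R^3,\xi_{\std})$. The same argument applies to parametrized links. This proves (i). Part (iii) follows because the monodromy is a homomorphism \cite{Kal}.
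\end{proof}

\section{Loops of hyperbolic links}

In this Section we prove Theorem \ref{thm:hyp} and Corollary \ref{cor:eight}. By Theorem \ref{thm:main}, the kernel of $\M(L)\to\Sym(L)$ is visible in any single diagram of $L$. We choose diagrams whose loops we can describe.

We use two standard facts about a hyperbolic link $L$ with $k$ components and exterior $X$. First, a periodic diffeomorphism of $(\NS^3,L)$ that is trivial in $\Sym(L)$ is the identity \cite{CR}. Second, the Dehn twists along $\partial X$ generate a free abelian subgroup of rank $2k$ in $\pi_0\Diff(X,\partial X)$.

\subsection{Rigid diagrams}

\begin{proof}[Proof of Theorem \ref{thm:hyp}(i)]
Take the rigid diagram $R$ evenly spaced, with a rounding that is invariant under its translational symmetries. Its component in $\G$ is a single chamber. So every loop of diagrams is homotopic to a path of translations ending in a symmetry of $R$. The mapping class of this loop is represented by a periodic unitary map. By Theorem \ref{thm:main}, every class in the kernel of $\M(L)\to\Sym(L)$ has this form. The periodic map is then the identity.
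\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:eight}]
The figure-eight knot has the standard diagram $R$ of size $6$ whose vertical edges, in cyclic order, join the rows
\[\{3,5\},\ \{4,6\},\ \{2,5\},\ \{1,3\},\ \{2,6\},\ \{1,4\}.\]
Its horizontal edges, in cyclic order, join the columns
\[\{4,6\},\ \{3,5\},\ \{1,4\},\ \{2,6\},\ \{1,3\},\ \{2,5\}.\]
In both lists any two cyclically consecutive pairs alternate, so $R$ is rigid.

The vertical edges have cyclic lengths $2,2,3,2,2,3$, and $\{3,5\}$ is not invariant under any non-trivial shift of the rows. So a non-trivial translational symmetry would shift the columns by $3$. It would take $\{3,5\}$ to $\{1,3\}$, and hence shift the rows by $4$. But this takes $\{4,6\}$ to $\{2,4\}$ rather than to $\{2,6\}$. Hence there is no such symmetry, and every loop of diagrams based at $R$ is unitary.

The two Thurston--Bennequin invariants of a diagram add up to minus its size. By \cite{EH}, Legendrian figure-eight knots have $\tb\le-3$, and there is a unique one with $\tb=-3$. It follows that both $L_+(R)$ and the mirror image of $L_-(R)$ are isotopic to $L$. So $\Sym_+(R)$ and $\Sym_-(R)$ have the same order. They are subgroups of $\Sym(R)\cong\Z/2$, and hence they coincide. Theorem \ref{thm:main} then applies to every loop, so every loop is unitary.

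Finally, trivialize $\xi_{\std}$ and consider the winding number of the tangent vector at a point of the knot during a loop. It does not depend on the path followed by the point, because $\rot(L)=0$. It equals $\pm1$ on the generator of $\pi_1(\U(2))$, which therefore has infinite order.
\end{proof}

\subsection{Closed Legendrian braids}

Let $\F$ be the space of Legendrian links in $J^1\NS^1$ that project to the base circle as $n$-fold coverings. Their fronts are graphs of $n$-valued functions with transverse crossings. Cutting a generic front at $x=0$ gives a positive braid $b\in B_n^+$. The fundamental group of the space of smooth closed braids is the centralizer $Z(b)\subseteq B_n$, so there is a homomorphism $\pi_1(\F)\to Z(b)$. It records the motion of the $n$ points over $x=0$.

The next lemma is a topological form of a known property of cyclic conjugation in Garside theory; compare \cite{DM}. We include a proof.

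\begin{lemma}\label{lem:garside}
The homomorphism $\pi_1(\F)\to Z(b)$ is injective.
\end{lemma}

\begin{proof}
Let $\F(b)\subset\F$ be the set of fronts that have no crossing over $0$ and represent $b\in B_n^+$. We claim that it is connected and simply connected. The generic fronts with a given word form a contractible set, since for fixed positions of the crossings they form a convex set. Generic paths change the word by the defining relations of $B_n^+$. All cycles of such relations are generated by commutations of disjoint relations and by the Zamolodchikov cycles of triples of generators \cite{Del,GGM}. These cycles bound discs in $\F(b)$. For the Zamolodchikov cycles, the discs are centered at a front with three simultaneous crossings, with a crossing simultaneous with a triple point, or with a quadruple point. This proves the claim, and we may use the sets $\F(b)$ as base points.

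For a factorization $b=vu$ in $B_n^+$, let $T(v,u)$ be the path from $\F(vu)$ to $\F(uv)$ that translates the crossings of $v$ across $0$. It is well defined up to homotopy, and
\[T(v_1v_2,u)=T(v_1,v_2u)\cdot T(v_2,uv_1).\]
The loop $\rho=T(b,1)$ is the full rotation of the base circle, so it commutes with all paths. Call a concatenation of paths $T(v,u)$ \emph{positive}, and call the product of the braids $v$ its \emph{label}.

A generic loop is a concatenation of paths $T(\sigma_i,u)^{\pm1}$, and $T(v,u)^{-1}=T(u,v)\rho^{-1}$. So every loop is $\rho^{-m}$ times a positive path. If its image in $Z(b)$ is trivial, that path has label $b^m$, as does $\rho^m$. It is therefore enough to show that positive paths starting at $\F(b)$ with the same label are homotopic.

Write $\preceq$ for left divisibility and $\wedge$ for the greatest common left divisor. Let $D(b)$ be the set of $g\in B_n^+$ such that $g\preceq bg$ and $g\preceq b^m$ for some $m$. We make three observations.

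\begin{itemize}
\item[(i)] The label of a positive path from $\F(b)$ lies in $D(b)$. Indeed, if $g$ is the label so far and $v\preceq g^{-1}bg$ is the next step, then $gv\preceq bg$. This divides both $bgv$ and $b^{m+1}$.
\item[(ii)] If $g\in D(b)$ and $v\preceq g\wedge b$, then $v^{-1}g\in D(v^{-1}bv)$. This is immediate from the definition.
\item[(iii)] If $g\in D(b)$ and $g\wedge b=1$, then $g=1$. Indeed, if $g\wedge b^j=1$, then $g\wedge b^{j+1}$ divides $bg\wedge b^{j+1}=b$. It also divides $g$, so it is trivial.
\end{itemize}

By (ii) and (iii), every element of $D(b)$ is the label of a positive path. We conclude by induction on the length of the label $g\ne1$. Put $d=g\wedge b$, and fix a positive path $\gamma$ from $\F(d^{-1}bd)$ with label $d^{-1}g$. Any positive path from $\F(b)$ with label $g$ starts with a step $T(v,\cdot)$ with $1\neq v\preceq d$. By induction, its remaining part is homotopic to $T(v^{-1}d,\cdot)\cdot\gamma$. So the whole path is homotopic to $T(d,\cdot)\cdot\gamma$, which depends only on $b$ and $g$.
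\end{proof}

\subsection{Twist positive braids}

In the coordinates $x=\theta$, $y=1-\tan^2\tau$ and $z=\theta+\varphi$, we have $\xi_+=\ker(dz-y\,dx)$. This identifies the complement of the axes with the region $\{y<1\}$ of $J^1\NS^1$, modulo $z\mapsto z+2\pi$. The zero section is a Legendrian great circle $C$. Shrinking a compact family in $\F$ towards the zero section gives a family of satellites of $C$, as in \cite{FMPsat}.

The link $\Lambda_\beta$ is the satellite whose pattern is $b=\beta\Delta^2$. Its K\'alm\'an loop is the satellite of $T(\beta,\Delta^2)$. The satellite of $\rho$ is a loop of translations of $\T^2$, so it is unitary.

Since $\tb(C)=-1$, the link $\Lambda_\beta$ is the closure of $\beta$ around the axis $A$. The contactomorphism that exchanges $\theta$ and $\varphi$ swaps the axes and reverses $C$. So, with its orientation reversed, $\Lambda_\beta$ is also the closure around $B$ of the word $\beta$ read backwards. If $\beta$ is twist positive, then so is this second braid.

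Given a grid diagram, follow its orientation and draw each horizontal edge in the direction of increasing $\theta$ and each vertical edge in the direction of decreasing $\varphi$. Tilting and smoothing this staircase gives a toric front without cusps, and its lift is a rounding of the diagram. Let $R$ be a diagram whose staircase approximates the front of $\Lambda_\beta$.

At a wall of $\G$, the two edges on the same circle are drawn as arcs that are disjoint, are nested, or together cover the circle. In the first two cases the staircase rounding extends across the wall: in the $w$-disc, let the longer arc pass closer to the origin. The third case corresponds to an exchange move of closed braids. The idea that enough twisting excludes such moves goes back to \cite{MN}.

\begin{lemma}\label{lem:nowrap}
If $\beta$ is twist positive, the third case does not occur in the path component of $R$ in $\G$.
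\end{lemma}

\begin{proof}
Suppose that it does, and consider the first such wall along a path starting at $R$. Up to that moment the staircase rounding moves through closed braids around both axes. By symmetry, we may assume that the two edges are horizontal. Just before the wall they lie at consecutive levels $\varphi_1$ and $\varphi_2$. Fix a point $\varphi_0\in A$ between them.

The pages $\{\theta=\text{const}\}$ are discs bounded by $A$ and punctured by the link. While $\theta$ lies in the arc drawn for the $i$-th edge, there is a puncture near $\varphi_i\in A$. It is joined to $\varphi_0$ by a short arc that no other strand crosses. The two drawn arcs cover the $\theta$-circle and overlap in two intervals. We go once around, switching from the first short arc to the second in one overlap and back in the other.

Transporting everything to one page, we obtain arcs $a$ and $a'$ from $\varphi_0$ to punctures with the following properties. The arc $a'$ meets each of $a$ and $\beta(a)$ only at $\varphi_0$, and it lies on the same side of both.

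Arcs from $\varphi_0$ to punctures are linearly ordered from left to right. Braids preserve this order, and conjugates of positive braids move every arc weakly to the right \cite{SW}. So twist positivity gives $\beta(a)\ge\Delta^2(a)$. On the other hand, if $a_1<a_2$ meet only at $\varphi_0$, then $a_2<\Delta^2(a_1)$.

If $a'$ lies to the right of $a$ and $\beta(a)$, we get $\beta(a)<a'<\Delta^2(a)$. If it lies to the left, we get $\beta(a)<\Delta^2(a')<\Delta^2(a)$. Both are contradictions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hyp}(ii)]
Take a class in the kernel of $\M(L)\to\Sym(L)$. By Theorem \ref{thm:main} and Lemma \ref{lem:nowrap}, it is represented by a loop of toric fronts without cusps. Lift this loop to a path $F_s$ in $\F$, starting at a front $F_0$ that is disjoint from its translates by $2\pi\Z$ in the $z$-direction.

Every $F_s$ is disjoint from its translates. Indeed, a first contact would be a tangency, and so a double point of the Legendrian link. Any two components of $F_0$ cross, so $F_1$ is a translate of $F_0$ as a whole. After composing with a unitary loop we may assume that $F_1=F_0$. Multiplying the fronts by a factor in $(0,1]$ keeps them in $\{y<1\}$ and disjoint from their translates. So our class is represented by the satellite of a loop in $\F$. Let $\zeta\in Z(b)$ be the image of that loop.

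The loop induces a diffeomorphism of the mapping torus of $b$, which is the complement of the closed braid in a solid torus around $C$. This manifold is hyperbolic because $b$ is pseudo-Anosov, so the diffeomorphism is isotopic to an isometry. The isometry acts trivially on the homology of the outer cusp. It therefore extends to a periodic diffeomorphism of $(\NS^3,L)$, which represents the smooth mapping class of our loop. That class is trivial, so the isometry is the identity.

Consequently $\zeta$ acts on the free group of the punctured disc as a power of $b$ followed by an inner automorphism. The braids that act by inner automorphisms are the powers of $\Delta^2$. Hence $\zeta=b^i\Delta^{2j}$ for some $i$ and $j$. By Lemma \ref{lem:garside}, the loop in $\F$ is $\rho^i\omega^j$, where $\omega=T(\Delta^2,\beta)$. Since $\rho=T(\beta,\Delta^2)\cdot\omega$ is unitary, our class is a power of the K\'alm\'an loop.

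It remains to see that $\omega$ lies in the kernel and has infinite order. As a loop of smooth closed braids, $\omega$ is homotopic to one full rigid rotation of the meridian discs. This rotation extends to a loop of rotations of $\NS^3$ around $C$, so $\omega$ is trivial in $\Sym(L)$. Throughout the homotopy the braids carry the constant framing $\partial_z$, which for Legendrian braids is the contact framing. The rigid rotation, by contrast, turns a framing once around every component. So, modulo reparametrization twists, the class of $\omega^{\pm1}$ in $\pi_0\Diff(X,\partial X)$ is a product of meridional twists, one on each boundary torus. The boundary twists are independent, so $\omega$ has infinite order in $\M(L)$.
\end{proof}

\subsection{Formally contractible loops}

\begin{proof}[End of the proof of Theorem \ref{thm:hyp}]
A formal Legendrian embedding carries a normal framing, obtained by transporting the contact framing along its homotopy of bundle maps. So the class in $\pi_0\Diff(X,\partial X)$ of a loop in $\Leg$ depends only on its formal homotopy class.

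Suppose that the loop is formally contractible. Then this class is trivial, and in particular the loop is trivial in $\Sym(L)$. By part (i) or (ii), and by \eqref{eq:exact}, the loop is a product of a unitary loop, reparametrization loops and, in case (ii), a power of $\omega$. The last two kinds of factors give independent boundary twists, so they do not occur.

The loop is therefore unitary. The winding number of the tangent vector at a marked point, in a trivialization of $\xi_{\std}$, is a formal invariant, and it is injective on $\pi_1(\U(2))$. Hence the loop is contractible.
\end{proof}

\end{document}
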